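\documentclass[10pt,a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
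\newtheorem{assump}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Optimal transport of the occupation measure of a diffusion\\ in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu_T$ be the occupation measure up to time $T$ of a reversible elliptic diffusion on a closed manifold of dimension four, and let $\mu$ be its invariant measure. Trevisan, Wang and Zhu found the exact asymptotics of $\W_2(\mu_T,\mu)$ for Langevin diffusions, by a linearization that is specific to the quadratic cost. We treat all the other Wasserstein distances. First, we show that $\sqrt{T/\ln T}\,\W_q(\mu_T,\mu)$ converges to a constant for every $1\le q<\infty$. The constant is the value of a martingale control problem, which we solve by a first-order differential equation in the Langevin case. Second, we show that $\W_\infty(\mu_T,\mu)$ is also of order $\sqrt{\ln T/T}$. Thus the Leighton--Shor exponent $3/4$, which governs independent points in their critical dimension, does not occur for diffusions.
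\end{abstract}

\noindent\textit{MSC2020 subject classifications:} 60J60, 49Q22, 60F25, 58J65.

\section{Introduction}\label{sec:intro}

Running an ergodic diffusion for a long time is a standard way to approximate a probability measure, and Wasserstein distances are a natural way to measure the error. Let $(X_t)_{t\ge0}$ be a diffusion with invariant probability measure $\mu$ on a compact connected $d$-dimensional Riemannian manifold $\cM$ without boundary, with geodesic distance $\rho$. The occupation measure and the Wasserstein distances are
\[
\mu_T=\frac1T\int_0^T\delta_{X_t}\,\dd t,\qquad \W_q(\nu_0,\nu_1)=\inf_\pi\|\rho\|_{L^q(\pi)},\quad 1\le q\le\infty,
\]
where $\pi$ ranges over the couplings of $\nu_0$ and $\nu_1$. By the work of Wang and Zhu \cite{WZ} and of Wang, Wu and Zhu \cite{WWZ}, for finite $q$,
\[
\E\,\W_q(\mu_T,\mu)\asymp
\begin{cases}
T^{-1/2}&\text{when }d\le3,\\
\sqrt{\ln T/T}&\text{when }d=4,\\
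T^{-1/(d-2)}&\text{when }d\ge5.
\end{cases}
\]
The largest length scales dominate when $d\le3$, and the smallest ones when $d\ge5$ (see also \cite{MT}). Dimension four is critical: all scales between $T^{-1/2}$ and $1$ contribute. In this dimension, and for the Langevin generator, Trevisan, Wang and Zhu \cite{TWZ} proved that
\begin{equation}\label{eq:TWZ}
\lim_{T\to\infty}\frac{T}{\ln T}\,\E\,\W_2^2(\mu_T,\mu)=\frac{\vol(\cM)}{8\pi^2}.
\end{equation}

For $n$ independent uniform points the critical dimension is two, and much more is known. The order is $\sqrt{\ln n/n}$ for finite $q$ \cite{AKT}. The constant for $q=2$ was predicted in \cite{CLPS} and established in \cite{AST}. For $q\ne2$ the problem remains nonlinear after the usual approximations \cite{AVT}, and exact asymptotics were obtained only recently, by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}; see also \cite{HWWM}. For $q=\infty$, Leighton and Shor \cite{LS} found the larger order $(\ln n)^{3/4}/\sqrt n$; see \cite{COPW} for a recent refinement.

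To our knowledge, both corresponding questions were open for diffusions in dimension four. Does a limit as in \eqref{eq:TWZ} exist when $q\neq2$? What is the order of $\W_\infty$? We answer both. For the Langevin diffusion with invariant density $p$, we obtain
\begin{equation}\label{eq:intro}
\W_q(\mu_T,\mu)\sim\kappa_q\Big(\int_\cM p^{1-q/2}\,\dd\vol\Big)^{1/q}\sqrt{\frac{\ln T}{8\pi^2T}}\quad(q<\infty),
\qquad \W_\infty(\mu_T,\mu)\asymp\sqrt{\frac{\ln T}{T}},
\end{equation}
with explicit constants $\kappa_q$ such that $\kappa_2=1$ and $\kappa_q\to\sqrt2$ as $q\to\infty$. Our results cover every smooth symmetric elliptic generator and every initial distribution.

We start from the method that Divol, Gu\'erin, Nguyen and Tran \cite{DGNT} developed to estimate $\mu$. They smooth $\mu_T$ with a kernel, bound $\W_2$ by a negative Sobolev norm \cite{Pey}, and control the fluctuations through the inverse of the generator. The Sobolev bound amounts to moving mass along one particular vector field, whose divergence is the smoothed version of $\mu_T-\mu$. One is free to add a divergence-free field to it, and we choose this correction scale by scale, as a function of the coarser scales. For finite $q$, the corrected field at a point converges to a controlled martingale, whose time variable is the logarithm of the scale. The martingale representation theorem then shows that the dual problem consists exactly of limits of gradients, and this gives the matching lower bound. For $q=\infty$, we make each increment of the field almost orthogonal to the sum of the previous ones.

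The work closest to our first result is \cite{AGGT}, where non-quadratic costs were first handled in a critical dimension; we use none of its statements. Transferring martingale problems to Fourier multipliers through separated frequencies is an idea of Bourgain \cite{Bou}. Keeping a multiscale sum bounded by orthogonal increments is an idea of Uchiyama \cite{Uch}, and nonlinear constructions of bounded fields with prescribed divergence appear in \cite{BB}.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:prelim} collects the estimates on the smoothed occupation measure, and Section~\ref{sec:mart} studies the martingale problem. Finite exponents are treated in Section~\ref{sec:finite}, and $q=\infty$ in Section~\ref{sec:infty}.

\medskip
\textbf{Notation.} From now on $d=4$. The law of $X_0$ is arbitrary and may depend on $T$, so that all statements are uniform in the starting point. We write $\|Y\|_r=(\E|Y|^r)^{1/r}$ for random variables and $\|f\|_{L^r}$ for functions. The conjugate exponent of $q$ is $q'$, and $\sigma$ is the uniform probability measure on the unit sphere $\Sp\subset\R^4$. The Fourier transform is $\widehat f(\omega)=\int e^{-ix\cdot\omega}f(x)\dd x$. Constants $c,C$ may change from line to line, and never depend on $T$ or on the law of $X_0$. For $T\ge2$ we set
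\[
\xi_T=\sqrt T(\mu_T-\mu),\qquad s_T=\sqrt{\frac{\ln T}{8\pi^2}},\qquad r_T=\frac{s_T}{\sqrt T}.
\]

\section{Main results}\label{sec:main}

\begin{assump}\label{ass}
The manifold $\cM$ is smooth, compact, connected, without boundary and of dimension four. The generator of $(X_t)$ is $\cA f=p^{-1}\dv(p\,a\nabla f)$, where $p$ is a smooth positive probability density and $a(x)$ is a positive definite symmetric endomorphism of $T_x\cM$, smooth in $x$. We write $\mu=p\,\vol$.
\end{assump}

The Langevin generator $\Delta+\langle\nabla\ln p,\nabla\rangle$ corresponds to $a=\mathrm{Id}$.

We first define the constants. Let $\m$ be a measure on $\Sp$ with an even, positive and continuous density, and let $\cH$ be the space of odd functions in $L^2(\m)$. Let $(B_t)_{t\in[0,1]}$ be a cylindrical Brownian motion on $\cH$, with its natural filtration. Thus $(B_t(f))$ is a centered Gaussian family with
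\[
\E[B_s(f)B_t(g)]=\min(s,t)\int fg\,\dd\m .
\]
A predictable process $(v_t)$ with values in $\cH^4$ is a random family of odd maps $v_t:\Sp\to\R^4$, and its stochastic integral takes values in $\R^4$. We set
\begin{equation}\label{eq:kappa}
\kappa_q(\m)=\inf\Big\{\Big\|\int_0^1v_t\,\dd B_t\Big\|_q:\ v\text{ predictable and bounded in }\cH^4,\quad \theta\cdot v_t(\theta)=1\Big\}.
\end{equation}
Here $\theta$ stands for the direction of a frequency, and the constraint is the divergence equation in Fourier variables. For a positive definite matrix $A$, we write $\kappa_q(A)$ for the value obtained with $\m=(\theta\cdot A\theta)^{-1}\sigma$. It is invariant under orthogonal conjugation of $A$, so $\kappa_q(a(x))$ is well defined.

\begin{theorem}[Finite exponents]\label{thm:finite}
Let Assumption~\ref{ass} hold and let $1\le q<\infty$. Then, as $T\to\infty$,
\[
\sqrt{\frac{8\pi^2T}{\ln T}}\;\W_q(\mu_T,\mu)\longrightarrow\Big(\int_\cM\kappa_q(a(x))^q\,p(x)^{1-q/2}\,\vol(\dd x)\Big)^{1/q}
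\]
in $L^r(\P)$ for every $r<\infty$. The limit is positive and finite.
\end{theorem}

In the isotropic case the control problem can be solved.

\begin{proposition}\label{prop:ode}
Let $1\le q<\infty$. The equation
\begin{equation}\label{eq:ode}
2s\,y'(s)=(q-2)s-\frac{4(y-1)(s+y)}{(2-y)^2},\qquad y(0)=1,
\end{equation}
has a unique analytic solution $y_q:[0,\infty)\to(0,2)$, and $\kappa_q:=\kappa_q(\mathrm{Id})$ is given by
\begin{equation}\label{eq:formula}
\ln\kappa_q=\frac12\int_0^\infty\Big(\frac1{s+1}-\frac1{s+y_q(s)}\Big)\dd s .
\end{equation}
The map $q\mapsto\kappa_q$ is nondecreasing, $\kappa_2=1$, and $\kappa_q\to\sqrt2$ as $q\to\infty$.
\end{proposition}

These two statements give the first half of \eqref{eq:intro}, and for $q=2$ we recover \eqref{eq:TWZ}. Linearization through the Poisson equation corresponds to the control $v_t(\theta)=\theta$. It produces the $L^q$ norm of a Gaussian vector, which grows like $\sqrt q$, whereas $\kappa_q$ is bounded. Since Theorem~\ref{thm:finite} is not uniform in $q$, this boundedness gives no upper bound on $\W_\infty$. That requires a different construction.

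\begin{theorem}[Infinite exponent]\label{thm:infty}
Let Assumption~\ref{ass} hold. For every $1\le r<\infty$ there is a constant $C$ such that, for all $T\ge2$,
\[
\|\W_\infty(\mu_T,\mu)\|_r\le C\sqrt{\frac{\ln T}{T}} .
\]
Moreover, for some $c>0$, we have $\W_\infty(\mu_T,\mu)\ge c\sqrt{\ln T/T}$ with probability tending to one.
\end{theorem}

\begin{remark}
The contrast with \cite{LS} has a simple informal explanation. To make an increment orthogonal to a direction $e$, we move mass inside the hyperplanes $e^\perp$. Moving it over $2^m$ wavelengths costs a factor $2^m$, while averaging over a piece of hyperplane of that size gains a factor $2^{-m(d-1)/2}$. The resulting series converges for $d=4$ and diverges for $d=2$. We do not prove that $\sqrt{T/\ln T}\,\W_\infty(\mu_T,\mu)$ has a limit.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Fluctuations of the occupation measure}

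Let $\Gamma(g)=\langle a\nabla g,\nabla g\rangle$ and $\cE(g)=\mu(\Gamma(g))$. For a bounded function $f$, put $\bar f=f-\mu(f)$ and
\begin{align*}
\|f\|_{-1}&=\langle\bar f,(-\cA)^{-1}\bar f\rangle_{L^2(\mu)}^{1/2}=\sup\{\mu(fg):\mu(g)=0,\ \cE(g)\le1\},\\
\|f\|_*&=\|f\|_{L^2}+\sup_{x\in\cM}\int_\cM\frac{|f(y)|}{\rho(x,y)^2}\,\mu(\dd y).
\end{align*}
We write $\langle\cdot,\cdot\rangle_{-1}$ for the bilinear form associated with $\|\cdot\|_{-1}$. In dimension four, $\|g\|_{L^4}^2\le C\cE(g)$ whenever $\mu(g)=0$, and $\int_P\rho(x,\cdot)^{-2}\dd\mu\le C\mu(P)^{1/2}$ for every set $P$. Hence
\begin{equation}\label{eq:norms}
\|f\|_{-1}\le C\|f\|_{L^{4/3}},\qquad\|f\|_*\le C\|f\|_{L^\infty}\,\mu(f\ne0)^{1/2}.
\end{equation}
The first part of the next lemma is a Bernstein inequality of the kind studied in \cite{GGW}.

\begin{lemma}\label{lem:fluct}
\begin{enumerate}[label=(\roman*)]
\item There is $c>0$ such that $\E e^{\xi_T(f)}\le C\exp(4\|f\|_{-1}^2)$ whenever $\|f\|_*\le c\sqrt T$. Consequently, $\|\xi_T(f)\|_r\le C_r(\|f\|_{-1}+T^{-1/2}\|f\|_*)$ for every bounded $f$ and every $r<\infty$.
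\item Let $f_T$ be smooth, with $2\|f_T\|_{-1}^2\to\tau^2$ and $\|f_T\|_*=o(\sqrt T)$. Then $\xi_T(f_T)$ converges in law to $\mathcal N(0,\tau^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gaussian upper bound for the heat kernel has two consequences. The law of $X_1$ is at most $C\mu$, and $\sup_x\E_x\int_0^1|f(X_t)|\dd t\le C\|f\|_*$.

(i) Let $V=2\bar f/\sqrt T$, so that $\|V\|_*\le Cc$. For $c$ small, Khasminskii's lemma gives $\E\exp\int_0^1V(X_t)\dd t\le2$. By the Feynman--Kac formula,
\[
\E\exp\int_1^TV(X_t)\dd t\le Ce^{(T-1)\lambda},\qquad\lambda=\sup\{\mu(Vg^2)-\cE(g):\mu(g^2)=1\}.
\]
For such a function $g$ and for $c$ small,
\[
\mu(Vg^2)=2\mu(g)\mu(V\bar g)+\mu(V\bar g^2)\le2\|V\|_{-1}\cE(g)^{1/2}+\tfrac12\cE(g).
\]
Thus $\lambda\le2\|V\|_{-1}^2=8\|f\|_{-1}^2/T$, and the Cauchy--Schwarz inequality gives the exponential bound. The moment bound follows by applying it to suitable multiples of $\pm f$.

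(ii) The contribution of the time interval $[0,1]$ tends to $0$ in $L^1(\P)$. Let $\psi=(-\cA)^{-1}\bar f_T$. Then
\[
\int_1^T\bar f_T(X_t)\dd t=\psi(X_1)-\psi(X_T)+M_T,\qquad\langle M\rangle_T=2\int_1^T\Gamma(\psi)(X_t)\dd t,
\]
where $M$ is a continuous martingale. The terms $\psi(X_1)$ and $\psi(X_T)$ are bounded in $L^2(\P)$, and $\mu(\Gamma(\psi))=\|f_T\|_{-1}^2$. By \eqref{eq:norms}, the Sobolev inequality and elliptic regularity,
\[
\|\Gamma(\psi)\|_{-1}\le C\|\nabla\psi\|_{L^2}\|\nabla\psi\|_{L^4}\le C\|f_T\|_{-1}\|f_T\|_{L^2}=o(\sqrt T).
\]
The stationary process satisfies $\mathrm{Var}(\mu_t(g))\le2\|g\|_{-1}^2/t$ for all $g\in L^2(\mu)$ \cite[Section 4]{DGNT}. Therefore $\langle M\rangle_T/T\to\tau^2$ in probability, and the martingale central limit theorem applies.
\end{proof}

\subsection{Smoothing and the linear flux}\label{sec:smooth}

A \emph{chart} is a geodesic ball $U$ of radius less than half the injectivity radius, identified with a ball of $\R^4$ by normal coordinates. In a chart, $\mu=\bar p(x)\dd x$, and the second-order part of $\cA$ is $\sum A_{ij}(x)\partial_i\partial_j$. At the center, $\bar p=p$, $A=a$ and the metric is Euclidean. Let $\zeta\in C_c^\infty(U)$ and let $\varphi$ be a Schwartz function. By \eqref{eq:norms} and scaling, uniformly in $x$ and $\ell\le1$,
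\begin{equation}\label{eq:single}
f=\zeta\,\ell^{-3}\varphi\Big(\frac{x-\cdot}{\ell}\Big)\quad\text{satisfies}\quad\|f\|_{-1}\le C,\qquad\|f\|_*\le C/\ell .
\end{equation}

For a vector field $V$ on $\cM$, we define the measure $\dv(V\mu)$ by $\int u\,\dd\dv(V\mu)=-\int\langle\nabla u,V\rangle\dd\mu$. If $F$ has compact support in a chart and $V=F/\bar p$, then $\dv(V\mu)=(\nabla\cdot F)\dd x$, where $\nabla\cdot$ is the Euclidean divergence. For a matrix field we write $(\nabla\cdot\Omega)_i=\sum_j\partial_j\Omega_{ij}$. This vector field is divergence-free when $\Omega$ is skew-symmetric.

Fix a smooth radial probability density $\eta$ supported in the unit ball of $\R^4$, and let $\eta_\ell=\ell^{-4}\eta(\cdot/\ell)$. Let $(\zeta_i)$ be a finite smooth partition of unity subordinate to charts $U_i$. Take $\ell_0\le1$ such that $\supp\zeta_i$ is at Euclidean distance more than $4\ell_0$ from $\partial U_i$ for every $i$. For $h\le\ell_0$ we define
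\[
S_h\nu=\sum_i\eta_h*(\zeta_i\nu),
\]
each convolution being taken in its chart. For every probability measure $\nu$,
\begin{equation}\label{eq:move}
\W_\infty(\nu,S_h\nu)\le Ch .
\end{equation}
Moreover $\dd S_h\mu/\dd\mu\to1$ uniformly as $h\to0$. In the chart $U_i$, define
\begin{equation}\label{eq:F}
F^i=\Big(\int_h^{\ell_0}\frac z\ell\,\eta_\ell(z)\,\dd\ell\Big)*(\zeta_i\xi_T).
\end{equation}
Since $\partial_\ell\eta_\ell=-\nabla\cdot(z\eta_\ell)/\ell$, we have $\nabla\cdot F^i=(\eta_h-\eta_{\ell_0})*(\zeta_i\xi_T)$. Let $g=\dd S_{\ell_0}\xi_T/\dd\mu$ and $V^0=a\nabla\cA^{-1}g$. We obtain the \emph{linear flux}
\begin{equation}\label{eq:lin}
V^{\lin}=V^0+\sum_iF^i/\bar p_i,\qquad\dv(V^{\lin}\mu)=S_h\xi_T .
\end{equation}
Elliptic regularity gives $\|V^0\|_{L^\infty}\le C_r\|g\|_{L^r}$ for $r>4$. By Lemma~\ref{lem:fluct}(i), all moments of $\|V^0\|_{L^\infty}$ are therefore bounded uniformly in $T$.

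\subsection{From fluxes to Wasserstein distances}

We need a version of the negative Sobolev bounds of \cite{Pey,Led} whose constant is close to one.

\begin{lemma}\label{lem:transport}
Let $f_0>0$ and $f_1\ge0$ be smooth probability densities with respect to $\mu$. Let $V$ be a smooth vector field with $\dv(V\mu)=(f_1-f_0)\mu$. For $q<\infty$ and $0<\eps<1$, with $f_\eps=\eps f_0+(1-\eps)f_1$,
\[
(1-\eps^{1/q})^q\,\W_q^q(f_0\mu,f_1\mu)\le\int_\cM|V|^q\min(f_0,f_\eps)^{1-q}\,\dd\mu .
\]
If $f_1>0$, then $\W_\infty(f_0\mu,f_1\mu)\le\sup_\cM|V|/\min(f_0,f_1)$.
\end{lemma}

\begin{proof}
Suppose first that $f_1>0$, and let $g_t=(1-t)f_0+tf_1$. The flow of $-V/g_t$ carries $f_0\mu$ to $g_t\mu$ \cite{Mos}. This proves the last claim, and also that $\W_q^q(f_0\mu,f_1\mu)\le\int_0^1\int|V|^qg_t^{1-q}\dd\mu\,\dd t$. In general, apply this bound to $f_0$, $f_\eps$ and $(1-\eps)V$. By convexity, $\W_q^q(f_\eps\mu,f_1\mu)\le\eps\W_q^q(f_0\mu,f_1\mu)$, and the triangle inequality concludes the proof.
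\end{proof}

The lower bound for $q=1$ uses a variant of M\"uller's sharp Lipschitz truncation \cite{Mul}, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:trunc}
For every $\tau>0$ there is a constant $C_\tau$ with the following property. For every $u\in C^1(\cM)$ there is a $(1+\tau)$-Lipschitz function $\tilde u$ such that
\[
\|\nabla(u-\tilde u)\|_{L^2}\le C_\tau\big(\|(|\nabla u|-1)_+\|_{L^2}+\|u\|_{L^2}\big).
\]
\end{lemma}

\section{The martingale problem}\label{sec:mart}

\subsection{Duality}

Let $G\in\R^4$ be the Gaussian vector obtained by applying $B_1$ to the map $\theta\mapsto\theta$. We call \emph{elementary} a random vector of the form
\begin{equation}\label{eq:elem}
\chi\big(B_{t_1}(f_1),\dots,B_{t_k}(f_k)\big)\,(B_t-B_s)(v),\qquad t_1,\dots,t_k\le s<t<1,
\end{equation}
where $f_j:\Sp\to\R$ and $v:\Sp\to\R^4$ are smooth and odd, and $\chi:\R^k\to\R$ is bounded together with all its derivatives. Let $\cS^\perp$ be the span of the elementary vectors with $\theta\cdot v(\theta)=0$ for all $\theta$. Let $\cS^\parallel$ be the span of those with $v(\theta)\in\R\theta$ for all $\theta$. The expression \eqref{eq:elem} makes sense for every $\m$, and we write $\E_\m$ when $\m$ must be specified.

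\begin{proposition}\label{prop:dual}
Let $1\le q<\infty$. Put $r=q'$ if $q>1$, and $r=2$ if $q=1$.
\begin{enumerate}[label=(\roman*)]
\item $\kappa_q(\m)=\inf\{\|G+N\|_q:N\in\cS^\perp\}$.
\item There is $Z$ in the $L^r$ closure of $\cS^\parallel$ such that $\|Z\|_{q'}\le1$ and $\E[G\cdot Z]=\kappa_q(\m)$.
\item We have $\kappa_q(\lambda\m)=\sqrt\lambda\,\kappa_q(\m)$ for $\lambda>0$, and $\kappa_q(\m)\le\kappa_q(\m')$ if $\m\le\m'$. In particular, $A\mapsto\kappa_q(A)$ is continuous.
\end{enumerate}
\end{proposition}

\begin{proof}
We use three standard facts, valid for every exponent $1<r<\infty$. Each centered $\R^4$-valued functional $Z\in L^r$ of $B$ can be written $Z=\int_0^1z_t\dd B_t$. The norm $\|Z\|_r$ is equivalent to $\|(\int_0^1\|z_t\|^2_{\cH^4}\dd t)^{1/2}\|_r$. The integrands of elementary vectors span a dense subspace of the predictable processes for the latter norm.

The map $\Pi v=(\theta\cdot v)\theta$ is an orthogonal projection of $\cH^4$ that preserves smoothness. Hence $Z^\parallel=\int\Pi z_t\,\dd B_t$ lies in the $L^r$ closure of $\cS^\parallel$, and $Z^\perp=Z-Z^\parallel$ lies in that of $\cS^\perp$. If $v$ is admissible in \eqref{eq:kappa}, then $\Pi(v_t-\theta)=0$. This proves (i).

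By (i) and the Hahn--Banach theorem, there is $Z$ with $\|Z\|_{q'}\le1$, $\E[G\cdot Z]=\kappa_q(\m)$, and $\E[N\cdot Z]=0$ for all $N\in\cS^\perp$. The symmetry $B\mapsto-B$ preserves $\cS^\perp$ and changes the sign of $G$. We may therefore replace $Z$ by $(Z(B)-Z(-B))/2$, which is centered. By It\^o's isometry, $\cS^\parallel$ and $\cS^\perp$ are orthogonal. It follows that $Z^\perp$ annihilates $\cS^\parallel$, and that $Z^\perp=Z-Z^\parallel$ annihilates $\cS^\perp$. The sum of these two spaces is dense among the centered vectors of $L^{r'}$. Thus $Z^\perp=0$, which proves (ii).

Homogeneity is clear. If $\m\le\m'$, write $B'=B+B''$, where $B''$ is independent of $B$ and has covariance given by $\m'-\m$. Conditioning \eqref{eq:elem}, built on $B'$, with respect to $B$ gives an elementary vector built on $B$ with the same $v$. Jensen's inequality and (i) give the monotonicity.
\end{proof}

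\subsection{Proof of Proposition~\ref{prop:ode}}

Near $(s,y)=(0,1)$, equation \eqref{eq:ode} reads $sy'=-2(y-1)+\frac{q-2}2s+\cdots$, with an analytic right-hand side. Since $-2$ is not a positive integer, the Briot--Bouquet theorem gives a unique local analytic solution, and $y'(0)=(q-2)/6$. If $q=2$, then $y\equiv1$. Otherwise, let
\[
y_*=\frac{2\sqrt{q-1}}{1+\sqrt{q-1}}\in[0,2).
\]
The right-hand side of \eqref{eq:ode} equals $(q-2)s$ at $y=1$, and $-(q-2)y_*$ at $y=y_*$. Thus $y$ stays strictly between $1$ and $y_*$ for $s>0$; when $q=1$, we use here that $y_*=0$ is itself a solution. In particular $y$ is global. Define
\[
\phi(s)=(1+s)^{q/2}\exp\Big(\frac q2\int_s^\infty\Big(\frac1{u+1}-\frac1{u+y(u)}\Big)\dd u\Big),\qquad H(t,x)=t^{q/2}\phi(|x|^2/t).
\]
The function $H$ is smooth for $t>0$ and extends continuously by $H(0,x)=|x|^q$. It satisfies $H\le C(t+|x|^2)^{q/2}$. We must show that $\kappa_q^q=H(1,0)$.

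We have $\phi'=q\phi/(2(s+y))$. With $s=|x|^2/t$, the Hessian $D=\nabla^2H$ has the tangential eigenvalue $\beta=2t^{q/2-1}\phi'>0$, of multiplicity three, and a radial eigenvalue $\alpha$. By \eqref{eq:ode},
\[
\frac\alpha\beta=1+\frac{2s\phi''}{\phi'}=1+\frac{(q-2)s-2sy'}{s+y}=\frac{y^2}{(2-y)^2}>0.
\]
Consequently
\begin{equation}\label{eq:HJB}
\int_{\Sp}\frac{\sigma(\dd\theta)}{\theta\cdot D^{-1}\theta}
=\frac2\pi\int_0^\pi\frac{\sin^2u\,\dd u}{\alpha^{-1}\cos^2u+\beta^{-1}\sin^2u}
=\frac{2\beta}{1+\sqrt{\beta/\alpha}}=\beta y=2\partial_tH .
\end{equation}
In particular $\partial_tH>0$, so that $H(t,x)\ge|x|^q$.

Let $v$ be admissible and $J_t=\int_0^tv_u\dd B_u$. Since $\theta\cdot v=1$, the Cauchy--Schwarz inequality gives $v\cdot Dv\ge(\theta\cdot D^{-1}\theta)^{-1}$. By It\^o's formula and \eqref{eq:HJB}, $H(1-t,J_t)$ is a local submartingale on $[0,1)$. It is dominated by an integrable variable, so $\E|J_1|^q\ge H(1,0)$.

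Conversely, equality in the Cauchy--Schwarz inequality holds for $v=D^{-1}\theta/(\theta\cdot D^{-1}\theta)$, with $D=\nabla^2H(1-t,J_t)$. This feedback is smooth in $(t,J_t)$ for $t<1$. Use it until the first time $\tau$ at which $|J_t|=R$ or $t=1-1/R$, and use $v=\theta$ afterwards. The control is admissible, and
\[
\E|J_\tau|^q\le\E H(1-\tau,J_\tau)=H(1,0).
\]
Hence $\tau\to1$ in probability as $R\to\infty$. Since $\|J_1\|_q\le H(1,0)^{1/q}+C_q\|\sqrt{1-\tau}\|_q$, formula \eqref{eq:formula} follows.

Monotonicity in $q$ is clear from \eqref{eq:kappa}. Finally, fix $s_0>0$ and $0<\eps<1$. For $q$ large, \eqref{eq:ode} gives $y'\ge q/4$ whenever $s\ge s_0/2$ and $1\le y\le2-\eps$. Hence $y_q(s_0)\ge2-\eps$ for $q$ large. By dominated convergence, $\ln\kappa_q\to\frac12\ln2$. \qed

\section{The limit for finite exponents}\label{sec:finite}

In this section we take
\[
h=T^{-1/2}(\ln T)^{1/4},\qquad\ell_t=\ell_0^{1-t}h^t\quad(0\le t\le1),
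\]
with $T$ large enough that $h<\ell_0$. Note that $h=o(r_T)$ and $h\sqrt T\to\infty$.

\subsection{Scales as a time variable}

Fix a chart $U$ and $\zeta\in C_c^\infty(U)$. For $0\le s\le t\le1$, an odd Schwartz function $\varphi$ and an even Schwartz function $\psi$, define the random fields
\begin{align*}
\sB_{s,t}[\varphi]&=\frac1{s_T}\int_{\ell_t}^{\ell_s}\big(\ell^{-3}\varphi(\cdot/\ell)\big)*(\zeta\xi_T)\,\frac{\dd\ell}\ell,&
\sP_{s,t}[\psi]&=\frac1{s_T}\int_{\ell_t}^{\ell_s}\big(\ell^{-2}\psi(\cdot/\ell)\big)*(\zeta\xi_T)\,\frac{\dd\ell}\ell .
\end{align*}
Then $\partial_j\sP_{s,t}[\psi]=\sB_{s,t}[\partial_j\psi]$. We also set
\[
\varphi^\sharp(\theta)=i\int_0^\infty\widehat\varphi(r\theta)\,\dd r,\qquad\m_x=\frac{\bar p(x)}{\theta\cdot A(x)\theta}\,\sigma\quad(x\in U).
\]
The function $\varphi^\sharp$ is real, smooth and odd. The field $F$ of \eqref{eq:F} equals $s_T\sB_{0,1}[z\eta]$. Since $\widehat{z\eta}=i\nabla\widehat\eta$ and $\eta$ is radial, $(z\eta)^\sharp(\theta)=\theta$.

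\begin{proposition}\label{prop:clt}
For every $r<\infty$ and $j\ge1$, uniformly in $x\in U$,
\begin{equation}\label{eq:moments}
\|\sB_{s,t}[\varphi](x)\|_r\le C,\qquad\|\nabla^j\sB_{s,t}[\varphi](x)\|_r\le C\ell_t^{-j},\qquad\|\sP_{s,t}[\psi](x)\|_r\le C\ell_s/s_T .
\end{equation}
For each $x\in U$, the family $(\sB_{s,t}[\varphi](x))_{s,t,\varphi}$ converges in finite-dimensional distributions to $(\zeta(x)(B_t-B_s)(\varphi^\sharp))_{s,t,\varphi}$, where $B$ is associated with $\m_x$. At two distinct points the convergence is joint, with independent limits.
\end{proposition}

\begin{proof}
The last two bounds follow from \eqref{eq:single}, Lemma~\ref{lem:fluct}(i) and Minkowski's inequality.

Write $\sB_{s,t}[\varphi](x)=\xi_T(f_x)/s_T$, where $f_x=\zeta k(x-\cdot)$ and $k$ has Fourier transform
\[
b(\omega)=\int_{\ell_t}^{\ell_s}\widehat\varphi(\ell\omega)\,\dd\ell .
\]
By \eqref{eq:single}, $\|f_x\|_*\le C/h=o(\sqrt T)$. Let $f'_x$ and $b'$ correspond to a second triple $(s',t',\varphi')$. We have $|\partial^\alpha b(\omega)|\le C_\alpha(1+|\omega|)^{-1-|\alpha|}$ uniformly in $T$, so $b$ and $b'$ stay in a bounded set of the symbol class $S^{-1}$.

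We use the basic pseudodifferential calculus \cite[Section 18.1]{Hor}. The operator $Kf=\bar p\,\zeta\,(-\cA)^{-1}(\zeta f-\mu(\zeta f))$ on $\R^4$ has a compactly supported kernel, order $-2$ and principal symbol $\bar p\zeta^2/(\omega\cdot A\omega)$. The number $\langle f_x,f'_{x'}\rangle_{-1}$ is the kernel of $b(D)Kb'(D)^*$ at $(x,x')$. These operators have symbols bounded in $S^{-4}$, so the kernel stays bounded for fixed $x\ne x'$. For $|\omega|\ge1$, the symbol equals $b\overline{b'}\bar p\zeta^2/(\omega\cdot A\omega)+O(|\omega|^{-5})$, uniformly in $T$. Therefore
\[
2\langle f_x,f'_x\rangle_{-1}=\frac{2\bar p(x)\zeta(x)^2}{(2\pi)^4}\int_{|\omega|\ge1}\frac{b(\omega)\overline{b'(\omega)}}{\omega\cdot A(x)\omega}\,\dd\omega+O(1).
\]
With $\epsilon(u)=\min(u,1/u)$, we have
\[
i r\,b(r\theta)=\varphi^\sharp(\theta)\mathbf 1_{\{1/\ell_s\le r\le1/\ell_t\}}+O\big(\epsilon(\ell_sr)+\epsilon(\ell_tr)\big).
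\]
The sphere $\Sp$ has area $2\pi^2$, so polar coordinates give
\[
2\langle f_x,f'_x\rangle_{-1}=\frac{\ln(\ell_0/h)}{4\pi^2}\,\zeta(x)^2\,\big|[s,t]\cap[s',t']\big|\int\varphi^\sharp\varphi'^\sharp\,\dd\m_x+O(1),
\]
uniformly in $x$. The prefactor is equivalent to $s_T^2$. The first bound in \eqref{eq:moments} now follows from Lemma~\ref{lem:fluct}(i). The convergence follows from Lemma~\ref{lem:fluct}(ii) and the Cram\'er--Wold device.
\end{proof}

We next realize $\cS^\perp$ by divergence-free fields and $\cS^\parallel$ by gradients.

\begin{proposition}\label{prop:real}
Let $N\in\cS^\perp$ and $Z\in\cS^\parallel$. Let $\alpha\in C_c^\infty(U)$ be such that $\zeta=1$ on $\supp\alpha$. There are a smooth random field $N_T$ with $\nabla\cdot N_T=0$ and a smooth random function $u_T$, both supported in $\supp\alpha$, such that for each $x\in U$
\[
\big(F(x)/s_T,\ N_T(x),\ \nabla u_T(x)\big)\longrightarrow\big(\zeta(x)G,\ \alpha(x)N,\ \alpha(x)Z\big)
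\]
in law, the limit being taken with $\m=\m_x$. All moments of the left-hand side are bounded uniformly in $x$ and $T$, and the limits at distinct points are independent. Moreover, there is $\gamma>0$ such that, for every $r<\infty$,
\begin{equation}\label{eq:u}
\sup_x\|u_T(x)\|_r\to0,\qquad\sup_x\|\nabla^2u_T(x)\|_r\le C_rT^{1/2-\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
We realize each elementary term \eqref{eq:elem} and add the results. Fix $g\in C_c^\infty(0,\infty)$ with integral $1$. Define $\varphi_j$ by $\widehat\varphi_j(r\theta)=-ig(r)f_j(\theta)$, so that $\varphi_j^\sharp=f_j$, and put
\[
\chi_T=\alpha\,\chi\big(\sB_{0,t_1}[\varphi_1],\dots,\sB_{0,t_k}[\varphi_k]\big).
\]
Since $t_1,\dots,t_k\le s$, \eqref{eq:moments} gives $\|\nabla^j\chi_T(x)\|_r\le C\ell_s^{-j}$ for $j=0,1,2$.

If $\theta\cdot v=0$, define a skew-symmetric even Schwartz matrix $\psi$ by
\[
\widehat\psi(r\theta)=-\frac{g(r)}r\,\big(v(\theta)\otimes\theta-\theta\otimes v(\theta)\big).
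\]
Then $(\nabla\cdot\psi)^\sharp=v$. The field $N_T=\nabla\cdot(\chi_T\sP_{s,t}[\psi])$ is divergence-free, and
\[
\big\|N_T(x)-\chi_T(x)\sB_{s,t}[\nabla\cdot\psi](x)\big\|_r\le C\|\nabla\chi_T(x)\|_{2r}\|\sP_{s,t}[\psi](x)\|_{2r}\le C/s_T .
\]
If $v(\theta)\in\R\theta$, define a scalar $\psi$ by $\widehat\psi(r\theta)=-r^{-1}g(r)\,\theta\cdot v(\theta)$. Then $(\nabla\psi)^\sharp=v$. We set $u_T=\chi_T\sP_{s,t}[\psi]$, and in the same way $\nabla u_T-\chi_T\sB_{s,t}[\nabla\psi]$ is $O(1/s_T)$ in $L^r(\P)$. The convergence and the moment bounds follow from Proposition~\ref{prop:clt}. Finally, $\|u_T(x)\|_r\le C/s_T$ and $\|\nabla^2u_T(x)\|_r\le C/\ell_t\le CT^{t/2}$, where $t<1$.
\end{proof}

\subsection{Localization}

Fix $1\le q<\infty$ and set
\[
w(x)=\frac{\kappa_q(a(x))}{\sqrt{p(x)}},\qquad I=\int_\cM w^q\,\dd\mu,\qquad R_T=\frac{\W_q(\mu_T,\mu)}{r_T}.
\]
By Propositions~\ref{prop:dual}(iii) and~\ref{prop:ode}, the function $w$ is continuous and positive. We have to prove that $R_T\to I^{1/q}$.

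Let $0<\eps<1$ and $x_0\in\cM$. In a chart centered at $x_0$, we have $\kappa_q(\m_{x_0})/\bar p(x_0)=w(x_0)$. We write $|\cdot|_x$ for the Riemannian norm at $x$, regarding $G$ and $N$ as vectors and $Z$ as a covector. Proposition~\ref{prop:dual} provides $N\in\cS^\perp$ and $Z\in\cS^\parallel$ such that, at $x=x_0$,
\begin{align}
&\E_{\m_x}|(G+N)/\bar p(x)|_x^q<w(x)^q+\eps,\label{eq:locN}\\
&\E_{\m_x}\Big[\frac{G\cdot Z}{\bar p(x)}-\frac{|Z|_x^{q'}}{q'}\Big]>\frac{w(x)^q}q-\eps&&\text{if }q>1,\label{eq:locZ}\\
&\E_{\m_x}\Big[\frac{G\cdot Z}{\bar p(x)}\Big]>w(x)-\eps,\qquad\E_{\m_x}(|Z|_x-1)_+^2<\eps&&\text{if }q=1.\label{eq:locZ1}
\end{align}
For the last two lines, one approximates $w(x_0)^{q-1}$ times the vector of Proposition~\ref{prop:dual}(ii). Each expectation involves finitely many Gaussian variables, whose covariances are continuous in $x$. The inequalities therefore hold on a small enough chart centered at $x_0$. On this chart we may also require $\E_{\m_x}|G/\bar p(x)|_x^2\le C_*$, with $C_*$ independent of $\eps$ and $x_0$. We cover $\cM$ by finitely many such charts $U_i$.

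Now let $\delta>0$. Choose disjoint compact sets $K_i\subset U_i$ such that $K_0=\cM\setminus\bigcup_{i\geq 1}K_i$ has $\mu(K_0)\le\delta$. Choose the partition of unity so that $\zeta_i=1$ near $K_i$. Choose cutoffs $0\le\alpha_i\le1$, equal to $1$ on $K_i$ and supported in $\{\zeta_i=1\}$. Applying Proposition~\ref{prop:real} in each chart, we define
\[
V=\frac{V^{\lin}}{s_T},\qquad\widetilde V=V+\sum_i\frac{N_T^i}{\bar p_i},\qquad u=\sum_iu_T^i .
\]
By \eqref{eq:lin},
\begin{equation}\label{eq:div}
r_T\dv(V\mu)=r_T\dv(\widetilde V\mu)=S_h\mu_T-S_h\mu .
\end{equation}

If $x\in K_i$, then $\zeta_j(x)=0$ for $j\ne i$. Hence $(V,\widetilde V,\dd u)(x)$ converges in law, with all its moments, to $(G/\bar p,(G+N)/\bar p,Z)$, computed in $U_i$. If $x\in K_0$, the upper limit of each moment is at most a constant $C_\eps$ independent of $\delta$, because $0\le\zeta_i,\alpha_i\le1$. For fixed $\eps$ and $\delta$, the moments are bounded uniformly in $x$ and $T$, so these limits can be integrated over $\cM$. Finally, by \eqref{eq:move},
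\[
R_T'=\W_q(S_h\mu_T,S_h\mu)/r_T\quad\text{satisfies}\quad|R_T'-R_T|\le Ch/r_T\to0 .
\]

\subsection{Proof of Theorem~\ref{thm:finite}}

\textbf{Upper bound.} Let $f_0$ and $f_1$ be the densities of $S_h\mu$ and $S_h\mu_T$ with respect to $\mu$. We know that $f_0\to1$ uniformly. By \eqref{eq:single} and Lemma~\ref{lem:fluct}(i), $\|f_1(x)-f_0(x)\|_2\le C/(h\sqrt T)\to0$. The weight $\min(f_0,f_\eps)^{1-q}$ of Lemma~\ref{lem:transport} is thus bounded, and tends to $1$ in probability at every point. With \eqref{eq:div}, that lemma gives
\[
(1-\eps^{1/q})^q(R_T')^q\le\int_\cM|\widetilde V|^q\dd\mu+o(1),
\]
where the error tends to $0$ in $L^1(\P)$.

For $i\ge1$, the variance of $\int_{K_i}|\widetilde V|^q\dd\mu$ tends to $0$, by asymptotic independence at distinct points. By \eqref{eq:locN}, its mean converges to a number at most $\int_{K_i}(w^q+\eps)\dd\mu$. The integral over $K_0$ has mean at most $C_\eps\delta+o(1)$. Since $R_T$ depends neither on $\delta$ nor on $\eps$, we can let $T\to\infty$, then $\delta\to0$, then $\eps\to0$. We obtain
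\begin{equation}\label{eq:upper}
\E(R_T^q-I)_+\to0 .
\end{equation}
This holds for every finite $q$, and $\W_q$ is nondecreasing in $q$. Hence $R_T$ and $R'_T$ are bounded in every $L^r(\P)$.

\medskip
\textbf{Lower bound for $q>1$.} Let $\beta=\min(1/2,q-1)$. For all $x,y\in\cM$,
\[
u(x)-u(y)\le|\nabla u(x)|\rho(x,y)+C\|u\|_{C^{1,\beta}}\,\rho(x,y)^{1+\beta}.
\]
We integrate this against an optimal coupling of $S_h\mu$ and $S_h\mu_T$. By \eqref{eq:div} and Young's inequality,
\begin{equation}\label{eq:young}
\int\langle\nabla u,V\rangle\dd\mu\le\frac1{q'}\int|\nabla u|^{q'}f_0\,\dd\mu+\frac{(R_T')^q}q+C\|u\|_{C^{1,\beta}}\,r_T^\beta\,(R_T')^{1+\beta}.
\end{equation}
For $r>8$, the Gagliardo--Nirenberg inequality gives $\|u\|_{C^{1,\beta}}\le C\|u\|_{W^{1,r}}^{1-\beta-4/r}\|u\|_{W^{2,r}}^{\beta+4/r}$. By \eqref{eq:u}, the $L^2(\P)$ norm of the left-hand side is at most $CT^{(1/2-\gamma)(\beta+4/r)}$. For $r$ large, this is $o(r_T^{-\beta})$. The last term of \eqref{eq:young} therefore tends to $0$ in mean. Taking expectations and using \eqref{eq:locZ}, we get
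\[
\liminf_{T\to\infty}\frac{\E R_T^q}q\ge\frac Iq-\eps-C_\eps\delta .
\]

\textbf{Lower bound for $q=1$.} Let $\tau>0$ and take $\tilde u$ from Lemma~\ref{lem:trunc}. By \eqref{eq:div}, $\int\langle\nabla\tilde u,V\rangle\dd\mu\le(1+\tau)R_T'$. Hence
\[
\int\langle\nabla u,V\rangle\dd\mu\le(1+\tau)R'_T+C_\tau\big(\|(|\nabla u|-1)_+\|_{L^2}+\|u\|_{L^2}\big)\|V\|_{L^2},
\]
with norms taken in $L^2(\mu)$. By \eqref{eq:u}, \eqref{eq:locZ1} and the Cauchy--Schwarz inequality,
\[
I-\eps-C_\eps\delta\le(1+\tau)\liminf_{T\to\infty}\E R_T+C_\tau(\eps+C_\eps\delta)^{1/2}(C_*+C_\eps\delta)^{1/2}.
\]

We let $\delta\to0$, then $\eps\to0$, and finally $\tau\to0$ when $q=1$. In both cases, $\liminf\E R_T^q\ge I$. Together with \eqref{eq:upper}, this gives $R_T^q\to I$ in $L^1(\P)$. Since all moments of $R_T$ are bounded, the theorem follows. \qed

\section{The infinite exponent}\label{sec:infty}

We now take $\ell_k=2^{-k}\ell_0$ for integers $k\ge0$, and $h=\ell_n$, where $n$ is defined by
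\[
C_0\sqrt{\ln T/T}\le\ell_n<2C_0\sqrt{\ln T/T}.
\]
The constant $C_0$ will be chosen large, and the constants $c,C$ below do not depend on it unless we say so. For $T$ large, $\frac12\ln T\le n\le\ln T$. We fix a partition of unity, and work in one chart until Section~\ref{sec:endinfty}. The field \eqref{eq:F} splits as
\[
F=\sum_{k=1}^nF_k,\qquad F_k=\big(\ell_k^{-3}(\nabla\Psi)(\cdot/\ell_k)\big)*(\zeta\xi_T),
\]
where $\nabla\Psi(z)=\int_1^2zt^{-5}\eta(z/t)\dd t$. Since this field is radial, we can take $\Psi$ smooth and supported in the ball of radius $2$.

\subsection{Averages along hyperplanes}

For $e\in\Sp$ write $y_e=y-(y\cdot e)e$. For $1\le k\le n$ and $m\ge0$, define
\begin{align*}
F^e_{k,m}(x)&=\int\eta(y)\,F_k\big(x+(2^m-1)\ell_ky_e\big)\,\dd y,\\
\Omega^e_{k,m}(x)&=\ell_k\int_{2^m-1}^{2^{m+1}-1}\!\!\int\eta(y)\,(e\otimes y_e-y_e\otimes e)\;e\cdot F_k(x+t\ell_ky_e)\,\dd y\,\dd t .
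\end{align*}
We extend both to $e\ne0$ as homogeneous functions of degree $0$. The matrix $\Omega^e_{k,m}$ is skew-symmetric. Since $e\cdot y_e=0$, the fundamental theorem of calculus in $t$ gives
\begin{equation}\label{eq:tele}
F^e_{k,0}=F_k,\qquad e\cdot(\nabla\cdot\Omega^e_{k,m})=e\cdot F^e_{k,m+1}-e\cdot F^e_{k,m}.
\end{equation}
For $m<k$, consider the entries of
\begin{equation}\label{eq:list}
(\ell_k\partial_x)^\alpha(2^{-m}\partial_e)^\gamma\big(2^mF^e_{k,m},\ 2^mF^e_{k,m+1},\ \ell_k^{-1}\Omega^e_{k,m}\big)(x).
\end{equation}
Let $Q_{k,m}(x)$ be the supremum of their absolute values over $e\in\Sp$, $|\alpha|\le2$ and $|\gamma|\le1$. It vanishes at distance more than $2\ell_0$ from $\supp\zeta$. We put $Q_{k,m}=0$ for $m\ge k$, and
\[
\Lambda=\sup_x\sum_{m\ge0}(m+1)\Big(\sum_{k=1}^nQ_{k,m}(x)^2\Big)^{1/2}.
\]

\begin{proposition}\label{prop:square}
If $C_0$ is large enough, then for every $b>0$ there is $C_b$ such that $\P(\Lambda>C_b\sqrt n)\le T^{-b}$ for all large $T$.
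\end{proposition}

\begin{proof}
\emph{Step 1: atoms.} We call a smooth function $f$ a $(k,m)$-atom if $f=\nabla\cdot g$, where
\[
|g|\le\ell_k^{-2}4^{-m},\qquad|f|\le\ell_k^{-3}4^{-m},
\]
and $g$ is supported in a plate $\{z:|e\cdot(z-x)|\le2\ell_k,\ |z-x|\le2^{m+2}\ell_k\}$ with $e\in\Sp$. Such a plate has volume at most $C8^m\ell_k^4$.

For all $\alpha,\gamma$ and $\frac12\le|e|\le2$, each entry of \eqref{eq:list} equals $C_{\alpha,\gamma}\,\xi_T(\zeta f)$ for some $(k,m)$-atom $f$. Indeed, its test function is a superposition, of total weight $O(2^m)$, of functions
\[
z\mapsto\ell_k^{-3}\int\eta(y)\,c(y)\,(\partial^{\alpha'}\Psi)\Big(\frac{x-z}{\ell_k}+ty_e\Big)\dd y,
\]
where $|\alpha'|\ge1$, $c$ is bounded and $2^m\le1+t\le2^{m+1}$. These functions are supported in the plate. For fixed $z$, the set of $y$ that contribute has $\eta$-mass at most $C(1+t)^{-3}\le C8^{-m}$. This gives the bound on $f$. Removing one derivative from $\Psi$ gives $g$ and its bound.

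Let $f_k=\nabla\cdot g_k$ be $(k,m)$-atoms, for $1\le k\le n$, and let $\sum c_k^2\le1$. Comparing amplitudes and volumes, we find $\int|g_k||g_l|\le C2^{-m}4^{-|k-l|}$. An integration by parts and \eqref{eq:norms} then give
\begin{equation}\label{eq:atoms}
\Big\|\zeta\sum_kc_kf_k\Big\|_{-1}\le C\Big\|\sum_kc_kg_k\Big\|_{L^2}\le C2^{-m/2},\qquad
\Big\|\zeta\sum_kc_kf_k\Big\|_*\le C\sum_k\frac{2^{-m/2}}{\ell_k}\le C\frac{2^{-m/2}}h .
\end{equation}

\emph{Step 2: suprema.} Fix $m$ and a cube $D\subset\R^4$ of side $h$, and put $\bar Q_k=\sup_DQ_{k,m}$. Cover $\Sp$ by at most $C8^m$ cubes $D'$ of side $2^{-m}/10$. On each $D\times D'$, apply the rescaled Sobolev embedding $W^{8,1}\subset L^\infty$ in the variables $(x,e)$. Since $h\le\ell_k$, Step 1 gives
\[
\bar Q_k\le C\max_{D'}\int|\xi_T(\zeta f)|\,\pi_{k,D'}(\dd f),
\]
where $\pi_{k,D'}$ is a deterministic probability measure on $(k,m)$-atoms.

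Let $c_k\ge0$ with $\sum c_k^2\le1$, and let $\tau=2^{m/2}\sqrt n$. We bound the maximum over $(D'_1,\dots,D'_n)$ by a sum, apply Jensen's inequality to the product of the measures $\pi_{k,D'_k}$, and sum over the $2^n$ choices of signs. This yields
\[
\E\exp\Big(\tau\sum_kc_k\bar Q_k\Big)\le(C8^m)^n\sup_{f_1,\dots,f_n}\E\exp\Big(C\tau\,\xi_T\Big(\zeta\sum_kc_kf_k\Big)\Big)\le e^{Cn(m+1)}.
\]
The last step uses Lemma~\ref{lem:fluct}(i) and \eqref{eq:atoms}. The lemma applies for $C_0$ large, because $\sqrt n/h\le\sqrt T/C_0$.

The unit sphere of $\R^n$ has a $\frac12$-net with at most $5^n$ points. By Markov's inequality, for every $L>0$,
\[
\P\Big(\Big(\sum_k\bar Q_k^2\Big)^{1/2}>2L(m+1)2^{-m/2}\sqrt n\Big)\le5^ne^{(C-L)n(m+1)} .
\]
We sum over $m\ge0$ and over at most $C16^n$ cubes $D$, and take $L$ large. The claim follows because $\sum_m(m+1)^22^{-m/2}<\infty$.
\end{proof}

\subsection{Construction of a bounded flux}

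The next statement is deterministic. The triangle inequality would only give $\|F\|_{L^\infty}\le C\sqrt n\,\Lambda$, and the correction removes the factor $\sqrt n$.

\begin{proposition}\label{prop:flux}
There is a smooth vector field $J$, compactly supported in the chart, such that $\nabla\cdot J=\nabla\cdot F$ and $\|J\|_{L^\infty}\le C\Lambda$.
\end{proposition}

\begin{proof}
We may assume $\Lambda>0$. Let $\lambda=C_1\Lambda$, with $C_1\ge1$ to be fixed in Step 2. Let $\vartheta:\R^4\to[0,1]$ be smooth, equal to $0$ for $|v|\le\lambda/2$ and to $1$ for $|v|\ge\lambda$, with $|\nabla\vartheta|\le C/\lambda$. Put
\[
\Omega_{k,m}(x,v)=\vartheta(v)\,\Omega^v_{k,m}(x),\qquad H_{k,m}(x,v)=\vartheta(v)\,v\cdot F^v_{k,m}(x).
\]
By \eqref{eq:tele} and the definition of $Q_{k,m}$, we have for $m<k$ and $j\le2$
\begin{gather}
v\cdot(\nabla_x\cdot\Omega_{k,m})=H_{k,m+1}-H_{k,m},\qquad|\nabla_vH_{k,m+1}|\le CQ_{k,m},\label{eq:H}\\
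|\nabla_x^j\Omega_{k,m}|\le C\ell_k^{1-j}Q_{k,m},\qquad|\nabla_v\nabla_x^j\Omega_{k,m}|\le C\frac{2^m}\lambda\ell_k^{1-j}Q_{k,m}.\label{eq:Om}
\end{gather}
Also $|F_k|+\ell_k|\nabla F_k|\le CQ_{k,0}$. These constants do not depend on $C_1$. Define smooth fields by $Y_k=0$ for $k\le0$ and
\[
Y_k(x)=Y_{k-1}(x)+F_k(x)+\sum_{m=0}^{k-1}(\nabla_x\cdot\Omega_{k,m})\big(x,Y_{k-1-m}(x)\big),
\]
where $\nabla_x$ acts on the first argument only. Thus a correction of range $2^m\ell_k$ takes its direction from a field that varies at that range. We set
\[
J(x)=F(x)+\nabla\cdot\Big[\sum_{k=1}^n\sum_{m=0}^{k-1}\Omega_{k,m}\big(x,Y_{k-1-m}(x)\big)\Big],
\]
where the derivative is now the total one. The matrix in brackets is skew-symmetric and compactly supported in the chart, so $\nabla\cdot J=\nabla\cdot F$. We fix $x$ and bound $J(x)$. Below, $\|\cdot\|$ is the $\ell^2$ norm in the index $k\le n$.

\emph{Step 1: the field $Y_n$ is bounded.} Let $\Delta_k=Y_k-Y_{k-1}$. Then $|\Delta_k|\le C\sum_mQ_{k,m}$, so $\|\Delta\|\le C\Lambda$. Consider an index $k$ with $|Y_{k-1}|\ge\lambda$, and write $v_m=Y_{k-1-m}$. We have $v_0\cdot F_k=H_{k,0}(v_0)$ and $v_{k-1}=v_k=0$. By \eqref{eq:H} and summation by parts,
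\[
Y_{k-1}\cdot\Delta_k=\sum_{m=0}^{k-1}\big(H_{k,m+1}(v_m)-H_{k,m+1}(v_{m+1})\big)+\sum_{m=0}^{k-1}(v_0-v_m)\cdot(\nabla_x\cdot\Omega_{k,m})(v_m).
\]
Hence
\[
|Y_{k-1}\cdot\Delta_k|\le C\sum_{m\ge0}Q_{k,m}\sum_{j=1}^{m+1}|\Delta_{k-j}| .
\]
By the Cauchy--Schwarz inequality, the sum of these terms over all such $k$ is at most $C\sum_m(m+1)\|Q_{\cdot,m}\|\,\|\Delta\|\le C\Lambda^2$.

Let $k_0\in\{0,\dots,n\}$ be the last index with $|Y_{k_0}|<\lambda$. If $k_0=n$, there is nothing to prove. Otherwise,
\[
|Y_n|^2=|Y_{k_0+1}|^2+\sum_{k=k_0+2}^n\big(2Y_{k-1}\cdot\Delta_k+|\Delta_k|^2\big)\le(\lambda+C\Lambda)^2+C\Lambda^2 .
\]

\emph{Step 2: derivatives.} Let $D_k=\ell_k|\nabla Y_k|$. We differentiate the recursion. Using \eqref{eq:Om} and $\ell_k=2^{-m-1}\ell_{k-1-m}$, we find
\[
D_k\le\frac12D_{k-1}+C\sum_mQ_{k,m}+\frac C\lambda\sum_{m<k}Q_{k,m}D_{k-1-m}.
\]
Since $\sum_m\sup_kQ_{k,m}\le\Lambda$, this gives $\|D\|\le(\frac12+C/C_1)\|D\|+C\Lambda$. We fix $C_1$ so that $C/C_1\le\frac14$. Then $\|D\|\le C\Lambda$.

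\emph{Step 3: conclusion.} The difference $J-Y_n$ consists of the terms in which the derivative falls on $Y_{k-1-m}$. By \eqref{eq:Om},
\[
|J-Y_n|\le\frac C\lambda\sum_k\sum_{m<k}Q_{k,m}D_{k-1-m}\le\frac C\lambda\,\Lambda\,\|D\|\le C\Lambda .
\]
Together with Step 1, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:infty}}\label{sec:endinfty}

The lower bound follows from $\W_\infty\ge\W_2$ and Theorem~\ref{thm:finite}. For the upper bound we may assume that $T$ is large, because $\W_\infty\le\mathrm{diam}(\cM)$.

Let $f_0$ and $f_1$ be the densities of $S_h\mu$ and $S_h\mu_T$ with respect to $\mu$. We first bound $f_1$ from below, following \cite[Section 4.1]{DGNT}. For $T$ large, $f_0\ge3/4$. By \eqref{eq:single}, we have $f_1(x)-f_0(x)=\xi_T(g_x)/(h\sqrt T)$, with $\|g_x\|_{-1}\le C$ and $\|g_x\|_*\le C/h$. Lemma~\ref{lem:fluct}(i), applied to a small multiple of $-h\sqrt Tg_x$, gives
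\[
\P\big(f_1(x)<1/2\big)\le Ce^{-cTh^2}\le CT^{-cC_0^2}.
\]
The function $f_1$ is $Ch^{-5}$-Lipschitz. A union bound over a net of mesh $ch^5$ shows that, for $C_0$ large in terms of $r$, we have $f_1\ge1/4$ on $\cM$ with probability at least $1-T^{-r}$. We fix such a $C_0$, and let the constants depend on it from now on.

Apply Propositions~\ref{prop:square} and~\ref{prop:flux} in each chart, with $b=r$, and replace each $F^i$ in \eqref{eq:lin} by the corresponding field $J^i$. Outside an event of probability $CT^{-r}$, we obtain a smooth vector field $V$ with
\[
\dv(V\mu)=\sqrt T(f_1-f_0)\mu,\qquad\|V\|_{L^\infty}\le\|V^0\|_{L^\infty}+C\sqrt{\ln T}.
\]
By Lemma~\ref{lem:transport} and \eqref{eq:move}, with probability at least $1-CT^{-r}$,
\[
\W_\infty(\mu_T,\mu)\le Ch+\frac4{\sqrt T}\big(\|V^0\|_{L^\infty}+C\sqrt{\ln T}\big).
\]
The moments of $\|V^0\|_{L^\infty}$ are bounded, and on the exceptional event we bound $\W_\infty$ by the diameter of $\cM$. This proves the theorem. \qed

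\appendix
\section{Proof of Lemma~\ref{lem:trunc}}\label{app}

Let $0<\delta<1/2$. Choose $r_0>0$ such that normal coordinates are $(1+\delta)$-bi-Lipschitz on every ball of radius $3r_0$. Let $g=(|\nabla u|-1)_+$, let $g^*$ be its Hardy--Littlewood maximal function, and set
\[
E=\{g^*\le\delta^5\}\cap\{|u|\le r_0/2\}.
\]
By the maximal inequality, $\mu(\cM\setminus E)\le C_\delta(\|g\|_{L^2}^2+\|u\|_{L^2}^2)$.

We claim that $u$ is $(1+C\delta)$-Lipschitz on $E$. Let $x,y\in E$ and $r=\rho(x,y)$. If $r\ge r_0$, then $|u(x)-u(y)|\le r$. Otherwise we use normal coordinates at $x$, in which $|x-y|=r$ and the Euclidean gradient of $u$ is at most $(1+\delta)(1+g)$. Let $\bar u(z)$ be the mean of $u$ over the Euclidean ball of center $z$ and radius $\delta r$. The means of $|\nabla u|$ over small balls centered at $x$ or $y$ are bounded, so
\[
|u(x)-\bar u(x)|+|u(y)-\bar u(y)|\le C\delta r .
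\]
On the segment $[x,y]$, we have
\[
|\nabla\bar u|\le(1+\delta)\big(1+C\delta^{-4}g^*(x)\big)\le1+C\delta .
\]
This proves the claim.

Let $\tilde u$ be a $(1+C\delta)$-Lipschitz extension of $u|_E$ to $\cM$, with $\tilde u=0$ if $E$ is empty. Then $\nabla\tilde u=\nabla u$ almost everywhere on $E$. Hence $\|\nabla(u-\tilde u)\|_{L^2}\le\|g\|_{L^2}+C\mu(\cM\setminus E)^{1/2}$. It remains to choose $\delta$ with $C\delta\le\tau$. \qed

{\footnotesize
\begin{thebibliography}{99}
\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady. On optimal matchings. \emph{Combinatorica} 4 (1984), 259--264.
\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173 (2019), 433--477.
\bibitem{AVT} L. Ambrosio, F. Vitillaro and D. Trevisan. Sharp PDE estimates for random two-dimensional bipartite matching with power cost function. arXiv:2405.09397, 2024.
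\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717, 2026.
\bibitem{Bou} J. Bourgain. Some remarks on Banach spaces in which martingale difference sequences are unconditional. \emph{Ark. Mat.} 21 (1983), 163--168.
\bibitem{BB} J. Bourgain and H. Brezis. On the equation $\dv Y=f$ and application to control of phases. \emph{J. Amer. Math. Soc.} 16 (2003), 393--426.
\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90 (2014), 012118.
\bibitem{COPW} X. Cheng, F. Otto, M. Palmieri and A. Wachtel. A geometrically linear approximation of min-max optimal matching. arXiv:2609.08680, 2026.
\bibitem{DGNT} V. Divol, H. Gu\'erin, D.-T. Nguyen and V. C. Tran. Measure estimation on a manifold explored by a diffusion process. arXiv preprint, 2024.
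\bibitem{GGW} F. Gao, A. Guillin and L. Wu. Bernstein-type concentration inequalities for symmetric Markov processes. \emph{Theory Probab. Appl.} 58 (2014), 358--382.
\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.
\bibitem{HWWM} W. Huang, R. Wang, Y. Wu and D. Meng. Exact endpoint asymptotics and almost-sure limits for uniform empirical measures in two dimensions. arXiv:2610.21070, 2026.
\bibitem{Led} M. Ledoux. On optimal matching of Gaussian samples. \emph{Zap. Nauchn. Sem. POMI} 457 (2017), 226--264.
\bibitem{LS} T. Leighton and P. Shor. Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9 (1989), 161--187.
\bibitem{MT} M. Mariani and D. Trevisan. Wasserstein asymptotics for Brownian motion on the flat torus and Brownian interlacements. arXiv preprint, 2023.
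\bibitem{Mos} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.
\bibitem{Mul} S. M\"uller. A sharp version of Zhang's theorem on truncating sequences of gradients. \emph{Trans. Amer. Math. Soc.} 351 (1999), 4585--4597.
\bibitem{Pey} R. Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.} 24 (2018), 1489--1501.
\bibitem{TWZ} D. Trevisan, F.-Y. Wang and J.-X. Zhu. Wasserstein asymptotics for empirical measures of diffusions on four dimensional closed manifolds. arXiv preprint, 2024.
\bibitem{Uch} A. Uchiyama. A constructive proof of the Fefferman--Stein decomposition of $BMO(\R^n)$. \emph{Acta Math.} 148 (1982), 215--241.
\bibitem{WWZ} F.-Y. Wang, B. Wu and J.-X. Zhu. Sharp $L^q$-convergence rate in $p$-Wasserstein distance for empirical measures of diffusion processes. arXiv preprint, 2024.
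\bibitem{WZ} F.-Y. Wang and J.-X. Zhu. Limit theorems in Wasserstein distance for empirical measures of diffusion processes on Riemannian manifolds. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023), 437--475.
\end{thebibliography}
}
\end{document}
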